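# Round points for flows by powers of the mean curvature and of σ_k, without pinching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension, every smooth closed strictly convex hypersurface contracting with speed $H^p$, $1<p<(3+\sqrt5)/2$, converges to a round point. The same holds for the powers $\alpha\in(\frac12,1+\frac1{\sqrt2})$ of the scalar curvature, which proves a conjecture of Alessandroni and Sinestrari in that range. It also holds for $\sigma_k^\alpha$ in explicit ranges containing $1\le\alpha\le1+1/k$. No pinching or symmetry is assumed. The proof combines a test function of the principal curvatures with the differential Harnack quantity in a new monotone integral.

## 1. Introduction

Let $M_0\subset\mathbb R^{n+1}$, $n\ge2$, be the smooth boundary of a convex body, with principal curvatures $\lambda_i>0$. Let $\sigma_j$ be their elementary symmetric functions, and put $E_j=\sigma_j/\binom nj$, $H=\sigma_1$, $K=\sigma_n$. We study
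$$\partial_tX=-F\nu,\qquad F=E_k^\alpha,\qquad p:=k\alpha>1, \tag{1.1}$$
where $\nu$ is the outer normal. The solution stays smooth and strictly convex, and shrinks to a point $x_*$ at a finite time $T$ ([GHL, Theorem 1.1 and Remark 5.1(2)]; see also [AMZ, S1]). It is a long-standing problem whether it always becomes round.

**Previous results.** Roundness is known for homogeneity $p=1$ (Huisken [H], Andrews [A4]) and for $k=n$ ([A3, AGN, BCD]). For $k<n$ and $p>1$ it was known in the following cases.

* The initial hypersurface is sufficiently pinched: Schulze [S2] for $H^p$, Alessandroni–Sinestrari [AS] for $\sigma_2^\alpha$, and Andrews–McCoy [AM] in general. Alessandroni and Sinestrari conjectured that their pinching assumption can be removed.
* $n=2$ and the speed is $H^p$ with $p\le5$: Schulze–Schnürer [S2, Appendix].
* The hypersurface is axially symmetric and $\alpha\le c(n,k)$: Li–Wang–Wu [LWW].
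* $\alpha=1$ and $2\le k\le n-1$: Luo–Wei–Zhang–Zhou [LWZZ], November 2026.

Closed strictly convex self-similar solutions are known to be spheres [GLM]. To my knowledge, for $n\ge3$ and arbitrary strictly convex initial data, roundness was not known for any power $p>1$ of the mean curvature. For $2\le k<n$ it was not known for any $\alpha>1/k$ other than $\alpha=1$.

Define
$$\alpha_k=\frac{k+2+\sqrt{k^2+4}}{2k}>1+\frac1k,$$
and, when $1/k<\alpha\le1$,
$$\kappa=\frac{n(k+1)(1-\alpha)(p-1)}{n-p}.$$

**Theorem.** *Let $1\le k\le n-1$, and assume one of the following:*

* **(A)** $1<\alpha<\alpha_k$;
* **(B)** $1/k<\alpha\le1$, *and either $k=2$ or $\kappa\le2\alpha/5$.*

*Put $\rho(t)=((p+1)(T-t))^{1/(p+1)}$. For every smooth closed strictly convex $M_0$, the hypersurfaces $(M_t-x_*)/\rho(t)$ converge smoothly to the unit sphere as $t\uparrow T$.*

In particular, convergence to a round point holds for:

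1. $H^p$ with $1<p<(3+\sqrt5)/2$, including $H^2$, in all dimensions;
2. $\sigma_2^\alpha$ with $\frac12<\alpha<1+\frac1{\sqrt2}$, in all dimensions $n\ge3$;
3. $\sigma_k^\alpha$ with $3\le k<n$ and $1<\alpha<\alpha_k$, and also for $\alpha$ in an interval to the right of $1/k$ and in an interval to the left of $1$.

The cases $n\ge3$, $\alpha\ne1$ are new. The theorem does not settle all exponents. It leaves out $\alpha\ge\alpha_k$ and, for $k\ge3$, part of the interval $(1/k,1)$.

**Method.** Like the maximum principle argument of Schnürer [Sch], which has its roots in [A3], our proof uses a homogeneous test function of the principal curvatures that is adapted to the speed. Its evolution is split into reaction and gradient terms, and the Codazzi equations reduce the gradient terms to a few scalar inequalities. Our test function is
$$W=\frac{E_kF^{n-k}}{K}.$$
Its gradient terms have the right sign for all $n$, $k$ and $\alpha$. Its reaction term does not, but it can be cancelled against the decay of the measure $F\,dA$. We therefore integrate instead of taking a maximum.

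For $\alpha=1$, a monotone integral based on a Codazzi inequality was found in [LWZZ], with a different integrand in general. As in that paper, we prove convergence of the support function before proving curvature bounds.

For $\alpha\ne1$, the evolution of $F\,dA$ contains an additional term, a multiple of the Harnack quantity of Andrews [A1]. The main new step is to absorb this term. For $\alpha>1$ we put a negative power of the Harnack expression into the integrand. For $\alpha<1$ we use the Harnack inequality together with a weighted integration by parts. For an earlier connection between Harnack and entropy estimates, see [A2].

## 2. Preliminaries

We place $x_*$ at the origin. Positive constants $c,C$ may depend on $n,k,\alpha$ and $M_0$. Write $h$ for the second fundamental form, $b=h^{-1}$, $F^{ij}=\partial F/\partial h_{ij}$, and
$$f=F^{1/p},\qquad \varphi=\log F,\qquad \gamma=1-\frac1\alpha,\qquad R=(k+1)\frac{\sigma_{k+1}}{\sigma_k}=(n-k)\frac{E_{k+1}}{E_k}.$$
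We use the operators
$$L=F^{ij}\nabla_i\nabla_j,\qquad \Gamma(u,v)=F^{ij}\nabla_iu\nabla_jv,\qquad \mathcal Du=\partial_tu-Lu-2\Gamma(\varphi,u),$$
and write $\Gamma(u)=\Gamma(u,u)$. Note that $\mathcal De^u=e^u(\mathcal Du-\Gamma(u))$.

The Newton–Maclaurin inequalities give
$$a:=F^{ij}(h^2)_{ij}=\alpha F(H-R)\ \ge\ pFE_1\ \ge\ pFf. \tag{2.1}$$
The standard evolution equations [AMZ, Section 3] are $\partial_tdA=-FH\,dA$ and
$$(\partial_t-L)F=aF,\qquad (\partial_t-L)h^i_j=\ddot F(\nabla^ih,\nabla_jh)+ah^i_j-(p-1)F(h^2)^i_j. \tag{2.2}$$
In particular $\mathcal D\varphi=a-\Gamma(\varphi)$. Since the Newton tensors are divergence free,
$$\nabla_iF^{ij}=\gamma F^{ij}\nabla_i\varphi. \tag{2.3}$$

### The Harnack quantity

Let $s(\theta,t)$ be the support function. Let $\bar g,\bar\nabla,d\theta$ be the metric, connection and measure of $S^n$, and let $\bar\partial_t$ denote the time derivative at fixed normal. In this parametrization
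$$b=\bar\nabla^2s+s\bar g,\qquad d\theta=K\,dA,\qquad \bar\partial_ts=-F=-\Psi(b),$$
where $\Psi(b)=E_k(b^{-1})^\alpha$. The function $\Psi^{-1/p}=(E_n/E_{n-k})^{1/k}$ is concave on positive definite matrices [AMZ, Section 2]. Hence
$$\ddot\Psi(V,V)\ge\Big(1+\frac1p\Big)\frac{(\dot\Psi V)^2}{\Psi}. \tag{2.4}$$

Put $\bar L=-\dot\Psi^{ij}\bar\nabla_i\bar\nabla_j$. We have $\partial_t\nu=\nabla F$ and $\bar\nabla_i\bar\nabla_ju=\nabla_i\nabla_ju-b^{lm}\nabla_mh_{ij}\nabla_lu$. Therefore
$$\bar\partial_tu=\partial_tu-b(\nabla F,\nabla u),\qquad \bar Lu=Lu-b(\nabla F,\nabla u),$$
and so $\bar\partial_t-\bar L=\partial_t-L$. Define
$$Q=\bar\partial_t\varphi,\qquad U=1+\Big(1+\frac1p\Big)tQ .$$
The next lemma is the Harnack computation of [A1].

**Lemma 1.** *We have $U>0$ and $\mathcal D\log U\ge(1+\frac1p)Q$.*

*Proof.* Differentiating $\bar\partial_ts=-\Psi(b)$ gives $\bar\partial_tF=(\bar L+a)F$, and then
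$$\bar\partial_t^2F=(\bar L+a)\bar\partial_tF+\ddot\Psi(\bar\partial_tb,\bar\partial_tb).$$
Substituting $\bar\partial_tF=QF$ and using (2.4), we get $\mathcal DQ\ge(1+\frac1p)Q^2$. Thus $\mathcal DU\ge(1+\frac1p)QU$. Since $U=1$ at $t=0$, the maximum principle gives $U>0$. Finally, $\mathcal D\log U=\mathcal DU/U+\Gamma(\log U)$. ∎

Consequently $Q>-1/t$, and
$$t_1F(\theta,t_1)\le t_2F(\theta,t_2)\qquad\text{for }0<t_1\le t_2<T. \tag{2.5}$$

## 3. The test function

At a given point, choose an orthonormal principal frame and set
$$u_l=\frac{\nabla_lu}{\sqrt{\lambda_l}},\qquad C_{lij}=\frac{\nabla_lh_{ij}}{\sqrt{\lambda_l\lambda_i\lambda_j}}.$$
By the Codazzi equations, $C_{lij}$ is totally symmetric. Write $C_l$ for the matrix $(C_{lij})_{i,j}$.

It is convenient to use probabilistic notation. Let $S$ be a random $k$-element subset of $\{1,\dots,n\}$ with
$$\mathbb P(S)=\lambda^S/\sigma_k,\qquad \lambda^S=\prod_{i\in S}\lambda_i .$$
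Put $\pi_l=\mathbb P(l\in S)\in(0,1)$. Exchanging two indices $j\neq l$ shows that
$$\lambda_j\,\mathbb P(l\in S,\ j\notin S)=\lambda_l\,\mathbb P(l\notin S,\ j\in S). \tag{3.1}$$

Let $C_{l,S}$ be the principal submatrix of $C_l$ indexed by $S$. Set $\xi_l=\operatorname{tr}C_{l,S}$ and $\eta_l=\mathbb E\xi_l$. For symmetric $V$,
$$\sigma_k(h+\varepsilon h^{1/2}Vh^{1/2})=\sigma_k(h)\,\mathbb E\det(\mathrm{Id}+\varepsilon V_S).$$
Expanding in $\varepsilon$ gives
$$F^{ll}=\frac{\alpha F\pi_l}{\lambda_l},\qquad \varphi_l=\alpha\eta_l,\qquad \Gamma(u,v)=\alpha F\sum_l\pi_lu_lv_l,$$
$$b^{ij}\ddot F(\nabla_ih,\nabla_jh)=\alpha F\sum_l\Big\{\mathbb E\big[\xi_l^2-|C_{l,S}|^2\big]+(\alpha-1)\eta_l^2\Big\}. \tag{3.2}$$
Define
$$N=\sum_l(1-\pi_l)\varphi_l^2\ \ge0 .$$

When $l$ is fixed, we write $\pi,\xi,\eta$ for $\pi_l,\xi_l,\eta_l$, and we put $d_j=C_{ljj}$. Thus $\xi=\sum_{j\in S}d_j$. Set
$$Y_l=\mathbb E\Big[\mathbf 1_{l\in S}\sum_{j\notin S}(d_j-\alpha\eta)^2+\mathbf 1_{l\notin S}\sum_{j\in S}d_j^2\Big],$$
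$$G_l=\operatorname{Var}\xi+\alpha(1-\pi)\eta^2+2\alpha\eta\operatorname{Cov}(\mathbf 1_{l\notin S},\xi)+Y_l. \tag{3.3}$$

**Lemma 2.** *We have*
$$\mathcal D\log W\le(p-1)FR-\alpha F\sum_lG_l, \tag{3.4}$$
$$G_l\ge\alpha(1-\pi)\eta^2+\Big(\sqrt{\operatorname{Var}\xi}-\alpha|\eta|\sqrt{\pi(1-\pi)}\Big)^2. \tag{3.5}$$
*In particular, $\mathcal D\log W\le(p-1)FR-FN$.*

*Proof.* By (2.2),
$$(\partial_t-L)\log K=b^{ij}\ddot F(\nabla_ih,\nabla_jh)+\alpha F\sum_l\pi_l|C_l|^2+na-(p-1)FH.$$
Also $(\log K)_l=\operatorname{tr}C_l$ and $\log W=(n-\frac{p-1}\alpha)\varphi-\log K$. Using (2.1) and (3.2), we obtain $\mathcal D\log W=(p-1)FR-\alpha F\mathcal G$, where
$$\mathcal G=\sum_l\Big\{\mathbb E\big[\xi_l^2-|C_{l,S}|^2\big]+(\alpha-1)\eta_l^2+\pi_l|C_l-\alpha\eta_l\mathrm{Id}|^2-\alpha(p-1)\pi_l\eta_l^2\Big\}.$$

Fix $S$, and split each $C_l$ with $l\in S$ into blocks according to $S$ and its complement. By total symmetry, the off-diagonal blocks contribute
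$$2\sum_{l,i\in S}\sum_{j\notin S}C_{lij}^2=2\sum_{j\notin S}|C_{j,S}|^2 .$$
Therefore
$$\begin{aligned}
&\sum_{l\in S}|C_l-\alpha\eta_l\mathrm{Id}|^2-\sum_{l=1}^n|C_{l,S}|^2\\
&\qquad\ge\sum_{l\in S}\Big[k\alpha^2\eta_l^2-2\alpha\eta_l\xi_l+\sum_{j\notin S}(C_{ljj}-\alpha\eta_l)^2\Big]+\sum_{l\notin S}\sum_{j\in S}C_{ljj}^2 .
\end{aligned}$$
Taking expectations, we see that $\mathcal G$ is at least the sum over $l$ of
$$\mathbb E\xi^2+(\alpha-1)\eta^2+\alpha\pi\eta^2-2\alpha\eta\,\mathbb E[\mathbf 1_{l\in S}\xi]+Y_l .$$
This equals $G_l$, because $\mathbb E[\mathbf 1_{l\in S}\xi]=\pi\eta-\operatorname{Cov}(\mathbf 1_{l\notin S},\xi)$. This proves (3.4).

For $j\ne l$ put
$$c_j=\mathbb P(j\in S\mid l\notin S)-\mathbb P(j\in S\mid l\in S).$$
Then $\sum_{j\ne l}c_j=k-(k-1)=1$. The inequality $c_j\ge0$ is equivalent to $\sigma_{k-1}^2\ge\sigma_{k-2}\sigma_k$ in the variables other than $\lambda_j,\lambda_l$, which follows from Newton's inequality. Both $\mathbb P(j\in S\mid l\notin S)$ and $\mathbb P(j\notin S\mid l\in S)$ are at least $c_j$. Hence
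$$Y_l\ge\sum_{j\ne l}c_j\big[\pi(d_j-\alpha\eta)^2+(1-\pi)d_j^2\big]\ge\pi(1-\pi)\alpha^2\eta^2 .$$
Together with $|\operatorname{Cov}(\mathbf 1_{l\notin S},\xi)|\le\sqrt{\pi(1-\pi)\operatorname{Var}\xi}$, this gives (3.5). ∎

The following refinement is needed only in case (B).

**Lemma 3.** *In case (B), for each $l$,*
$$G_l-\kappa\,\pi\eta\,\frac{(\sigma_{k+1}/H)_l}{\sigma_k}\ \ge\ \frac\alpha{100}(1-\pi)\eta^2 .$$

*Proof.* Write $d(J)=\sum_{j\in J}d_j$. Then
$$H^2(\sigma_{k+1}/H)_l=\sum_{|J|=k+1}\lambda^J\sum_i\lambda_i\big(d(J)-d_i\big).$$
The terms with $i\in J$ sum to $\sum_S\lambda^Sd(S)\sum_{i\notin S}\lambda_i^2$. The terms with $i\notin J$ sum to
$$k\sum_{|V|=k+2}\lambda^Vd(V)=\frac2{k+1}\sum_{|V|=k+2}\lambda^V\sum_{S\subset V}d(S).$$
Thus $(\sigma_{k+1}/H)_l=\sigma_k\,\mathbb E[\delta\xi]$, where
$$\delta(S)=H^{-2}\Big(\sum_{i\notin S}\lambda_i^2+\frac2{k+1}\sum_{\substack{i<j\\ i,j\notin S}}\lambda_i\lambda_j\Big)\in[0,1].$$
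This identity is algebraic in the $d_j$. Taking all $d_j=1$ gives $\mathbb E\delta=m:=\sigma_{k+1}/(H\sigma_k)$. In particular $\operatorname{Var}\delta\le m$.

Put $z=\lambda_l/H\in(0,1)$, and let primes indicate that $\lambda_l$ is omitted. Since $\sigma'_{k-1}\sigma'_{k+1}\le(\sigma_k')^2$,
$$\pi m=z\,\frac{\sigma'_{k-1}(\lambda_l\sigma'_k+\sigma'_{k+1})}{\sigma_k^2}\le z\,\frac{\sigma_k'}{\sigma_k}=z(1-\pi).$$

If $\eta=0$, the lemma follows from (3.5). Otherwise define $x\ge0$ and $G$ by
$$\operatorname{Var}\xi=(1-\pi)\eta^2x^2,\qquad G_l=(1-\pi)\eta^2G .$$
Then
$$\pi\eta\,\mathbb E[\delta\xi]\le\pi m\eta^2+\pi|\eta|\sqrt{m\operatorname{Var}\xi}\le(1-\pi)\eta^2(z+x\sqrt z).$$
So it suffices to prove
$$\Delta:=G-\kappa(z+x\sqrt z)\ge\alpha/100 .$$
By (3.5), $G\ge\alpha+(x-\alpha)_+^2$. Using $x\le\alpha+(x-\alpha)_+$ and completing the square, we get
$$\Delta\ge\alpha-\kappa z(1+\kappa/4)-\kappa\alpha\sqrt z. \tag{3.6}$$
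If $\kappa\le2\alpha/5$, the right side is at least $\alpha(1-\frac{11}{25}-\frac25)=\frac4{25}\alpha$, and we are done.

Now let $k=2$. Since $n\ge3$ and $\frac12<\alpha\le1$,
$$\kappa\le\frac{9(1-\alpha)(2\alpha-1)}{3-2\alpha}\le\min\Big\{\alpha,\ \frac45,\ \frac94(2\alpha-1)\Big\}.$$
The three bounds follow, respectively, from $(4\alpha-3)^2\ge0$, from $90\alpha^2-143\alpha+57>0$, and from $\alpha\ge\frac12$.

If $z\le\frac25$, then (3.6) gives
$$\Delta\ge\alpha\Big(1-\frac{12}{25}-\frac45\sqrt{\frac25}\Big)>\frac\alpha{100}.$$

If $z\ge\frac25$, we use (3.1) to rewrite (3.3) as
$$G_l=\operatorname{Var}\xi+\mathbb E\Big[\mathbf 1_{l\notin S}\Big(\sum_{j\in S}\Big\{\frac{\lambda_l}{\lambda_j}(d_j-\alpha\eta)^2+(d_j+\alpha\eta)^2\Big\}-(2\alpha^2+\alpha)\eta^2\Big)\Big].$$
Each expression in braces is at least $4\alpha^2\eta^2\lambda_l/(\lambda_l+\lambda_j)$. For $S=\{i,j\}$ not containing $l$,
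$$\frac{\lambda_l}{\lambda_l+\lambda_i}+\frac{\lambda_l}{\lambda_l+\lambda_j}\ge\frac{4\lambda_l}{2\lambda_l+\lambda_i+\lambda_j}\ge\frac{4z}{1+z}.$$
Hence $G\ge x^2+\alpha^2(\frac{16z}{1+z}-2)-\alpha$. Also $\kappa(z+x\sqrt z)\le x^2+\frac65\kappa z$. Therefore
$$\Delta\ge\alpha^2\Big(\frac{16z}{1+z}-2\Big)-\alpha-\frac65\kappa z .$$
The right side is concave in $z$, so it suffices to check the endpoints. At $z=1$ it is at least $\alpha(6\alpha-\frac{11}5)\ge\frac25$. At $z=\frac25$ it is at least $\frac{18}7\alpha^2-\frac{79}{25}\alpha+\frac{27}{25}>\frac1{10}$. ∎

## 4. The monotone integral

**Lemma 4.** *For every smooth function $v$ on the evolving hypersurface,*
$$\int v\,(Q+FN-a)\,F\,dA=-\int\big[\Gamma(v,\varphi)+v\Gamma(\varphi)\big]F\,dA, \tag{4.1}$$
$$\frac d{dt}\int vF\,dA=\int\Big[\mathcal Dv+v\big(\gamma(Q+FN)-FR\big)\Big]F\,dA. \tag{4.2}$$

*Proof.* Since $Q=\partial_t\varphi-F\sum_l\varphi_l^2$, we have
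$$Q+FN=\partial_t\varphi-\frac1\alpha\Gamma(\varphi)=\frac{LF}F+a-\frac1\alpha\Gamma(\varphi). \tag{4.3}$$
Multiply by $vF$ and integrate by parts using (2.3). As $\gamma+1/\alpha=1$, this gives (4.1).

By (2.3) and (4.1),
$$\int\big[Lv+2\Gamma(\varphi,v)\big]F\,dA=\frac1\alpha\int\Gamma(\varphi,v)F\,dA=-\frac1\alpha\int v\big[Q+FN-a+\Gamma(\varphi)\big]F\,dA .$$
Insert this and (4.3) into
$$\frac d{dt}\int vF\,dA=\int\big[\partial_tv+v(\partial_t\varphi-FH)\big]F\,dA .$$
Since $a/\alpha-FH=-FR$, we obtain (4.2). ∎

Choose the exponents
$$\text{(A)}\quad q=\frac1{p-1},\ \ r=\frac{\gamma p}{p+1}\in(0,1);\qquad\qquad \text{(B)}\quad q=\frac{n-p}{(n-k)(p-1)},\ \ r=0.$$
Set
$$\ell=q\log W-r\log U,\qquad d\mu=e^\ell F\,dA,\qquad I(t)=\int_{M_t}d\mu=\int_{M_t}W^qU^{-r}F\,dA .$$

**Proposition 5.** *In case (A), $I'\le-c\int FN\,d\mu$. In case (B), with $\beta=-\gamma\ge0$, we have $I'\le\frac\beta tI-c\int FN\,d\mu$. Hence in both cases*
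$$\sup_{[T/2,T)}I<\infty,\qquad \int_{T/2}^T\!\int FN\,d\mu\,dt<\infty. \tag{4.4}$$

*Proof.* Apply (4.2) with $v=e^\ell$. Lemmas 1 and 2 give
$$I'\le\int\Big[\Big(\gamma-r\frac{p+1}p\Big)Q+\gamma FN+\big(q(p-1)-1\big)FR-q\alpha F\sum_lG_l-\Gamma(\ell)\Big]d\mu. \tag{4.5}$$

*Case (A).* The coefficients of $Q$ and $FR$ vanish, and $\alpha\sum_lG_l\ge N$. So
$$I'\le-(q-\gamma)\int FN\,d\mu .$$
The condition $q>\gamma$ is equivalent to $k\alpha^2-(k+2)\alpha+1<0$, which holds for $1<\alpha<\alpha_k$.

*Case (B).* Put
$$\vartheta=\frac{E_{k+1}}{E_1E_k}=\frac{n(k+1)}{n-k}\,\frac{\sigma_{k+1}}{H\sigma_k}\in(0,1].$$
By (2.1),
$$\big(q(p-1)-1\big)FR=k(1-\alpha)\vartheta FE_1\le\beta\vartheta a .$$
The first three terms of the integrand in (4.5) are therefore at most
$$-\beta(1-\vartheta)(Q+FN)-\beta\vartheta(Q+FN-a)\le\frac\beta t-\beta\vartheta(Q+FN-a).$$
Applying (4.1) with $v=\vartheta e^\ell$ gives
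$$I'\le\frac\beta tI+\int\Big[\beta\vartheta\,\Gamma(\log\vartheta+\ell+\varphi,\ \varphi)-\Gamma(\ell)-q\alpha F\sum_lG_l\Big]d\mu .$$
Now $\log\vartheta+\varphi=\log(\sigma_{k+1}/H)-\beta\varphi+\text{const}$, and
$$\beta\vartheta\,\Gamma(\ell,\varphi)-\Gamma(\ell)\le\tfrac14\beta^2\vartheta^2\Gamma(\varphi)\le\beta^2\vartheta\,\Gamma(\varphi).$$
So the last integrand is at most
$$\beta\vartheta\,\Gamma\Big(\log\frac{\sigma_{k+1}}H,\varphi\Big)-q\alpha F\sum_lG_l=-q\alpha F\sum_l\Big[G_l-\kappa\pi_l\eta_l\frac{(\sigma_{k+1}/H)_l}{\sigma_k}\Big].$$
By Lemma 3 this is at most $-cFN$.

To obtain (4.4), integrate the inequality for $I$ in case (A), and the resulting inequality for $t^{-\beta}I$ in case (B). ∎

## 5. Proof of the theorem

From now on $t\ge T/2$, and all functions are regarded as functions of the normal $\theta$. Put
$$\Omega=\frac{f^n}K,\qquad \Theta=\frac{f^{p+1}}U .$$
Then $W=\Omega f^{(n-k)(p-1)}$ and $F/K=\Omega f^{p-n}$. In both cases it follows that
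$$d\mu=\Omega^{q+1}\Theta^r\,d\theta. \tag{5.1}$$
Since $k\le n-1$, Maclaurin's inequalities give $f^n\ge K$ and $f^{n-1}\ge E_{n-1}=KE_1(b)$, where $E_1(b)=\frac1n\operatorname{tr}b$. Thus
$$\Omega\ge1,\qquad \Omega\ge fE_1(b),\qquad E_1(b)\le\Omega^{(n-1)/n}K^{-1/n}. \tag{5.2}$$

We use the rescaled quantities
$$\tau=-\log\rho,\qquad \tilde s=s/\rho,\qquad \tilde b=b/\rho,\qquad \tilde F=\rho^pF,\qquad \tilde U=\rho^{p+1}U .$$
Then $d\tau=\rho^{-p-1}dt$. Because $M_t$ shrinks to the origin,
$$s(\theta,t)=\int_t^TF(\theta,t')\,dt',\qquad \tilde s(\theta,\tau)=\int_\tau^\infty e^{\tau-\tau'}\tilde F(\theta,\tau')\,d\tau'. \tag{5.3}$$
Spheres of radius $\rho(t)$ solve (1.1) and vanish at time $T$. By the comparison principle, the inradius of $M_t$ is at most $\rho(t)$, and
$$\min\tilde s\le1\le\max\tilde s. \tag{5.4}$$

### Step 1. The diameter of $M_t$ is at most $C\rho$

*Case (A).* We have $\bar\partial_t\big[(tf^{p+1})^{-1}\big]=-t^{-2}\Theta^{-1}$. Integrating over $[t,T)$ and applying Jensen's inequality gives
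$$\frac1{tf^{p+1}(\theta,t)}\ge\frac1{T^2}\int_t^T\Theta^{-1}dt'\ge\frac{T-t}{T^2}\Big(\frac1{T-t}\int_t^T\Theta^r\,dt'\Big)^{-1/r}.$$
Since $r(p+1)=\gamma p$, this implies
$$\tilde F^\gamma\le\frac C{T-t}\int_t^T\Theta^r\,dt' .$$
By (4.4), (5.1) and $\Omega\ge1$, we conclude that $\int\tilde F^\gamma d\theta\le C$.

Let $t_j=T-2^{-j}(T-t)$. By (2.5) and (5.3),
$$s(\theta,t)\le C\sum_{j\ge1}\rho(t_j)\tilde F(\theta,t_j).$$
As $0<\gamma<1$, it follows that
$$\int s^\gamma d\theta\le C\sum_{j\ge1}\rho(t_j)^\gamma\le C\rho(t)^\gamma .$$
For each $X\in M_t$ we have $s\ge\langle X,\theta\rangle_+$. Hence $|X|\le C\rho$.

*Case (B).* Let $D$ be the diameter of $M_t$. Then $0\le s\le D$, $|\bar\nabla s|\le D$ and $\int s\,d\theta\ge c_nD$. Let $w$ be the width of $M_t$ in a unit direction $e$.

Since $n\ge2$, there is a smooth function $\chi:S^n\to[0,1]$ that vanishes near $\pm e$ and satisfies $\int(1-\chi+|\bar\nabla\chi|)\,d\theta\le c_n/2$. Up to rotation it depends only on $n$. Then
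$$\int\chi E_1(b)\,d\theta=\int\Big(\chi s-\frac1n\langle\bar\nabla\chi,\bar\nabla s\rangle\Big)d\theta\ge\frac{c_n}2D .$$
Here $r=0$, so $\int\Omega\,d\theta\le I\le C$. Hölder's inequality and (5.2) now give
$$D^n\le C\int_{\operatorname{supp}\chi}\frac{d\theta}K\le C\int_{M_t}\big(1-\langle\nu,e\rangle^2\big)dA .$$
Using $\Delta_{M_t}X=-H\nu$ and the monotonicity of $\int H\,dA$ under inclusion of convex bodies, we have
$$\int_{M_t}\big(1-\langle\nu,e\rangle^2\big)dA=\int_{M_t}H\langle X,e\rangle\langle\nu,e\rangle\,dA\le CwD^{n-1}.$$
So every width is at least $cD$. By John's ellipsoid theorem the inradius is at least $cD$, and therefore $D\le C\rho$.

In both cases, (2.5) and (5.3) give $s\ge\frac12(T-t)F$. We have thus shown
$$\tilde s+|\bar\nabla\tilde s|+\tilde F\le C. \tag{5.5}$$

### Step 2. $\tilde s\to1$ uniformly

Summing (3.1) over $j\ne l$ gives $k\lambda_l(1-\pi_l)\ge\lambda_{\min}\pi_l$. Hence $(k+1)\lambda_l(1-\pi_l)\ge\lambda_{\min}$. In a $\bar g$-orthonormal principal frame, $\varphi_l^2=\lambda_l(\bar\nabla_l\varphi)^2$. With (5.2) this yields
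$$\Omega N\ge c\,\Omega\lambda_{\min}|\bar\nabla\varphi|^2\ge cf|\bar\nabla\varphi|^2 .$$
So (4.4) and (5.1) imply
$$\iint\tilde U^{-r}\,\tilde F^{(1+r)(1+1/p)-2}\,|\bar\nabla\tilde F|^2\,d\theta\,d\tau<\infty .$$
The exponent of $\tilde F$ is $-(k-1)/p$ in case (A) and $1/p-1$ in case (B). It is nonpositive in both cases, so (5.5) gives
$$\iint\tilde U^{-r}|\bar\nabla\tilde F|^2\,d\theta\,d\tau<\infty. \tag{5.6}$$

Next,
$$\bar\partial_t\big(t^{p/(p+1)}F\big)=\frac p{p+1}\,t^{-1/(p+1)}UF,\qquad \tilde U\tilde F\,d\tau=\rho^pUF\,dt .$$
With (5.5), these give $\int_\tau^{\tau+1}\tilde U\tilde F\,d\tau'\le C$ for every $\theta$. Since $0\le r<1$, we also have $\tilde F^2\tilde U^r\le C(1+\tilde U\tilde F)$. The Cauchy–Schwarz inequality and (5.6) therefore show that
$$\int_\tau^{\tau+1}\!\!\int|\bar\nabla(\tilde F^2)|\,d\theta\,d\tau'\longrightarrow0\qquad(\tau\to\infty).$$

For a function $u$ on $S^n$, let $\omega(u)=\iint|u(\theta)-u(\theta')|\,d\theta\,d\theta'$. For $x,y\ge0$ we have $(x-y)^2\le|x^2-y^2|$. Together with the $L^1$ Poincaré inequality, this gives
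$$\omega(\tilde F)^2\le C\omega(\tilde F^2)\le C\int|\bar\nabla(\tilde F^2)|\,d\theta .$$
Hence $\int_\tau^{\tau+1}\omega(\tilde F)\,d\tau'\to0$, and (5.3) yields $\omega(\tilde s)\to0$. The functions $\tilde s$ are uniformly Lipschitz, so their oscillation tends to zero. By (5.4), $\tilde s\to1$ uniformly.

### Step 3. $\tilde F\to1$ uniformly

Fix $\varepsilon\in(0,1)$ and put $t^\pm=t\pm\varepsilon(T-t)$. By (2.5),
$$\frac{t^-}t\big(s(t^-)-s(t)\big)\le\varepsilon(T-t)F(t)\le\frac{t^+}t\big(s(t)-s(t^+)\big).$$
Divide by $\rho(t)$ and use Step 2. Uniformly in $\theta$, as $t\uparrow T$,
$$(1+\varepsilon)^{\frac1{p+1}}-1-o(1)\le\frac{\varepsilon\tilde F}{p+1}\le1-(1-\varepsilon)^{\frac1{p+1}}+o(1).$$
Letting $\varepsilon\to0$ proves the claim.

### Step 4. Curvature bounds and smooth convergence

We have $\bar\partial_t\operatorname{tr}b=-\bar\Delta F-nF$. The Codazzi tensor $b$ on $S^n$ satisfies
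$$\bar\Delta b=\bar\nabla^2\operatorname{tr}b+nb-(\operatorname{tr}b)\bar g .$$
Since $\Psi$ is convex and homogeneous of degree $-p$, it follows that
$$(\bar\partial_t-\bar L)E_1(b)\le(p-1)F-aE_1(b).$$
After rescaling and using (2.1), this becomes
$$(\partial_\tau-\rho^{p+1}\bar L)E_1(\tilde b)\le(p-1)\tilde F+\big(1-p\tilde F^{1+1/p}\big)E_1(\tilde b).$$
By Step 3, the last coefficient tends uniformly to $1-p<0$. The maximum principle gives $E_1(\tilde b)\le C$, so the rescaled principal curvatures are bounded below by a positive constant. They are also bounded above, because $\sigma_k\ge\lambda_{\max}\lambda_{\min}^{k-1}$ and $\tilde F\le C$.

Thus $\tilde b$ stays in a compact set of positive definite matrices, and the equation
$$\partial_\tau\tilde s=\tilde s-\Psi(\bar\nabla^2\tilde s+\tilde s\bar g)$$
is uniformly parabolic and concave in the second derivatives. The Evans–Krylov and Schauder estimates [L] bound all derivatives of $\tilde s$, uniformly for large $\tau$. Interpolating with Step 2, we obtain $\tilde s\to1$ in $C^j(S^n)$ for every $j$. This proves the theorem. ∎
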